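\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\ann}{ann}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
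\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sM}{\mathsf{M}}

\title[Stable cohomology of moduli of sheaves in higher dimensions]{Stable cohomology of moduli of sheaves and of Quot schemes in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Betti numbers of moduli spaces of sheaves on a surface were conjectured by Coskun and Woolf to stabilize as the second Chern class grows. We solve the corresponding problem in every dimension $d\geq 3$. On any smooth complex projective $d$-fold, the rational cohomology of the moduli space of slope-stable torsion-free sheaves stabilizes when $\ch_d\to-\infty$ and the rest of the Chern character is fixed. The same holds for Hilbert and Quot schemes as the constant term of the Hilbert polynomial grows. The limit is freely generated by tautological classes over the cohomology of a space of Donaldson--Uhlenbeck type. For Hilbert schemes of curves, this space is the Chow variety.
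\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History}
Let $X$ be a smooth connected complex projective variety of dimension $d\geq 2$, with Betti numbers $b_j$, and put
\[
P_X(t)=\prod_{\substack{j,k\geq 0\\ (j,k)\neq(0,0)}}\bigl(1-(-1)^jt^{j+2k}\bigr)^{-(-1)^jb_j}.
\]
The following is a consequence of the formula in~\cite{Got}.

\begin{thm}[G\"ottsche]
If $X$ is a surface, then each Betti number of $\Hilb^m(X)$ is eventually independent of $m$, and the limits are the coefficients of $P_X(t)$.
\end{thm}

In higher rank, stabilization was first predicted in gauge theory, by Atiyah and Jones~\cite{AJ}. Coskun and Woolf~\cite{CW} conjectured that the Betti numbers of the moduli spaces of sheaves on a surface stabilize as $c_2\to\infty$, with the same limit as in rank one. They established the corresponding motivic statement for rational surfaces whose canonical class has negative degree. The first two Betti numbers in rank two had been computed by Li~\cite{Li}.

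Much less is known when $d\geq3$. Moduli spaces of sheaves and Hilbert schemes of curves are then highly singular and reducible, and they are mostly studied one variety and one Chern character at a time; see~\cite{ABJR,Ram} for recent work and further references. The stabilization theorems that we know of in this setting concern a different limit, where a finite length is fixed and the dimension of the ambient space grows~\cite{HJNTY,AGMMR}.

\subsection{Prerequisites and guides to the literature}
We use the basic theory of Quot schemes and stable sheaves, for which~\cite{HL} is sufficient, together with compactly supported cohomology. The facts we need are collected in \S\ref{sec:prelim}.

\subsection{The goal of this paper}
We show that stabilization holds in all dimensions $d\geq3$, with no hypothesis on the variety, the polarization or the Chern classes, and we identify the limit. The new feature is the presence of curves. When the top Chern character of a sheaf becomes very negative, the sheaf may acquire many singular points, but it may also degenerate more and more along a curve. Our result says that in low degrees, cohomology sees nothing of the latter except the underlying $1$-cycle.

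\subsection{An outline of our results}

\subsubsection{The spaces}\label{sss:spaces}
Fix an ample class $H$ and a class $v\in H^{\mathrm{even}}(X,\Q)$ whose component $r$ in degree zero is positive. For $m\in\Z$, let $\cM_m$ be one of the following.
\begin{enumerate}
\item[(M)] Here $d\geq3$, and $\cM_m$ is the moduli space of $\mu_H$-stable torsion-free sheaves $K$ with $\ch K=v-m[\mathrm{pt}]$.
\item[(Q)] Here $d\geq2$, a coherent sheaf $F$ is fixed, and $\cM_m$ is the Quot scheme of subsheaves $K\subset F$ with $\ch K=v-m[\mathrm{pt}]$.
\end{enumerate}
Hilbert schemes of subschemes of any dimension are the case $F=\cO_X$ of (Q). In case (M), we write $F=K^{\vee\vee}$.

\subsubsection{The base}
For $K\in\cM_m$, let $G\subset F$ be the largest subsheaf containing $K$ such that $\dim G/K\leq1$, and let $\gamma$ be the $1$-cycle of $G/K$. In case (M), $G$ is taken up to isomorphism. Let $\cB$ be the set of all pairs $(G,\gamma)$ that arise for some $m$, and write
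\[
\varpi_m:\cM_m\to\cB,\qquad K\mapsto(G,\gamma).
\]
On a threefold, in case (M), we have $G=K^{\vee\vee}$. Thus $\varpi_m$ records the same data as the passage from the Gieseker to the Donaldson--Uhlenbeck compactification~\cite{GSTW}.

\subsubsection{The stable cohomology}
Let $\Lambda$ be the free graded-commutative $\Q$-algebra on the positive degree part of $H^*(X,\Q)[u]$, where $\deg u=2$. Its Poincar\'e series is $P_X(t)$. Tautological classes give a ring homomorphism $\Lambda\to H^*(\cM_m,\Q)$; see \S\ref{subsec:taut} and \S\ref{sss:normalize}.

\begin{thm}\label{thm:main}
The set $\cB$ has a locally compact Hausdorff topology for which $\varpi_m$ is continuous, proper and surjective for all $m\gg0$. For every $N$ there is an $m_0$ such that for $m\geq m_0$, the ring homomorphism
\[
H^*(\cB,\Q)\otimes\Lambda\to H^*(\cM_m,\Q)
\]
is an isomorphism in degrees $\leq N$. In particular, every Betti number of $\cM_m$ is eventually constant.
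\end{thm}

There is also an integral statement.

\begin{thm}\label{thm:integral}
In case {\rm(M)}, assume that $r$ and $c_1\cdot H^{d-1}$ are coprime. Then in both cases, for every $i$ and all $m\gg0$,
\[
H^i(\cM_m,\Z)\simeq H^i(\cM_{m+1},\Z).
\]
\end{thm}

\subsubsection{Curves}
For $\beta\in H_2(X,\Q)$, let $\Chow_\beta(X)$ be the Chow variety of effective $1$-cycles of class $\beta$. Let $\Quot(F,\beta,n)$ parametrize quotients of $F$ of dimension $\leq1$, class $\beta$ and Euler characteristic $n$.

\begin{cor}\label{cor:curves}
Let $F$ be a coherent sheaf of positive rank. In any fixed range of degrees and for $n\gg0$,
\[
H^*(\Quot(F,\beta,n),\Q)\simeq H^*(\Chow_\beta(X),\Q)\otimes\Lambda.
\]
\end{cor}

For $d=3$ and $F=\cO_X$, these are the spaces $I_n(X,\beta)$ of Donaldson--Thomas theory.

\begin{rmk}
Our bounds are polynomial in $N$, so the stable range grows at least like a positive power of $m$. We have not tried to optimize them. Strictly semistable sheaves are not treated. Case (M) excludes surfaces, where the double duals do not stay bounded as $m$ grows, so nothing is claimed about the original conjecture of~\cite{CW}.
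\end{rmk}

\subsection{A sketch of the method}
Theorem~\ref{thm:main} follows from the Leray--Hirsch argument once we know that every fiber of $\varpi_m$ has cohomology $\Lambda$ in a uniform range. These fibers are Quot schemes of sheaves $G$ with arbitrary singularities. We study them by removing subsets that have no compactly supported cohomology in low degrees.

\subsubsection{One point}
For quotients supported at one point, we find affine fibrations of large rank. They show that the cohomology tends to that of $BU$, whatever $G$ is (\S\ref{sec:punctual}).

\subsubsection{Many points}
The cohomology groups of punctual Quot schemes form a factorizable sheaf on the symmetric powers of $X$. Along an interval, its compactly supported cohomology is dual to a bar construction. The punctual result forces this bar construction to be highly connected in large weight. It follows that quotients avoiding a given non-empty closed subset do not contribute in low degrees (\S\ref{sec:points}).

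\subsubsection{Curves}
Choose one subsheaf $G'\subset G$ whose quotient is pure with cycle $\gamma$. We show that the subsheaves not contained in $G'$ do not contribute either (\S\ref{sec:curves}). What remains of the fiber is a Quot scheme of points of $G'$.

\subsection{Relation to other work}
Lemma~\ref{lem:affine} is well known; versions appear in~\cite{CC} for quiver Grassmannians and in~\cite[\S2]{Ram} for Quot schemes. Affine fibrations of large rank are used to prove stabilization in~\cite{AGMMR}, where the rank comes from the ambient dimension.

The technique of controlling the bar construction of a factorizable sheaf degree by degree, through connectivity estimates on strata, is due to Ho~\cite{Ho1}, who applied it to homological stability in~\cite{Ho2}. Proposition~\ref{prop:open} is a stratified relative of the local-to-global principle of Kupers and Miller~\cite{KuM}, and the cells in its proof are of Fox--Neuwirth--Fuks type~\cite{Fuk}. The argument of Appendix~\ref{app} is the proof of Gruson's theorem on faithful modules (see~\cite{Vas}), with the exponents recorded.

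\section{Preliminaries}\label{sec:prelim}
Here we fix our language and recall the standard results used later.

\subsection{Notation and conventions}
Moduli spaces carry their reduced structure and the classical topology. Cohomology means sheaf cohomology, and $\kk$ denotes an arbitrary field. We fix a very ample multiple $\cO_X(1)$ of $H$ and measure degrees with it.

We write $(\cO,\mm)$ for the local ring of $X$ at a closed point, and $\ell(s)=\len(\cO/\mm^s)$. A coherent sheaf on $X$ is \emph{$g$-admissible} if it has positive rank and each stalk is generated by $g$ elements. Torsion is allowed. We use the same term for $\cO$-modules.

A statement about $g$-admissible objects and degrees $\leq N$ holds \emph{uniformly for $b\gg0$} if it holds whenever $b$ exceeds a bound depending only on $d$, $g$ and $N$. Since $N$ is arbitrary, we freely enlarge it when quoting such a statement.

\subsection{Negligible spaces}

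\begin{defn}
A locally compact Hausdorff space $Y$ is \emph{$N$-negligible} if $H^i_c(Y,\kk)=0$ for all $i\leq N$ and all fields $\kk$.
\end{defn}

For a variety, this implies the same vanishing over $\Z$. The following properties come from the long exact sequence of a closed subset, the Leray spectral sequence and the K\"unneth formula.
\begin{enumerate}[(N1)]
\item If $Y$ has a finite filtration by closed subsets with $N$-negligible successive differences, then $Y$ is $N$-negligible. Whenever we \emph{stratify} by an invariant, it is semicontinuous with finitely many values, so this applies.
\item If all fibers of a continuous map $Y\to S$ are $N$-negligible, then so is $Y$.
\item A finite product is $N$-negligible if one factor is, or if $N+1$ factors are $0$-negligible.
\item Let $Z$ be closed in a compact space $Y$. If $Y\setminus Z$ is $(N+1)$-negligible, then restriction to $Z$ is an isomorphism in degrees $\leq N$ over every field. Conversely, the latter implies that $Y\setminus Z$ is $N$-negligible.
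\end{enumerate}

\subsection{Quot schemes}
We regard points of Quot schemes as subsheaves.

\subsubsection{Cycles}\label{sss:cycles}
In a flat family of sheaves of dimension $\leq j$, the associated $j$-cycle varies continuously, and algebraically after seminormalizing the base~\cite{Fog}, \cite[I.3, I.6]{Kol}. Thus, for an effective $1$-cycle $\gamma$,
\[
Q_n(G,\gamma)=\{K\subset G:\ \dim G/K\leq1,\ [G/K]=\gamma,\ \chi(G/K)=n\}
\]
is a closed subset of a Quot scheme. We put $\Quot_b(G)=Q_b(G,0)$. It has a proper map $\pi_b:\Quot_b(G)\to\Sym^bX$ and a rank $b$ tautological bundle, whose Chern classes we denote by $c_i$.

\subsubsection{Factorization}\label{sss:fact}
For a finitely generated $\cO$-module $G$, let $P_b(G)$ be the projective variety of its submodules of colength $b$. For a sheaf $G$, the fiber of $\pi_b$ over $\sum b_xx$ is $\prod P_{b_x}(G_x)$. More generally, near a sum of two cycles with disjoint supports, $\pi_b$ is the product of the two corresponding maps.

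For $\Sigma\subset X$ locally closed, put $\Quot_b(G)_\Sigma=\pi_b^{-1}(\Sym^b\Sigma)$. If $\Sigma'$ is closed in $\Sigma$, we can stratify this space by the length supported on $\Sigma'$. The strata are
\[
\Quot_a(G)_{\Sigma'}\times\Quot_{b-a}(G)_{\Sigma\setminus\Sigma'}.
\]

\subsubsection{Affine fibrations}
Let $E'\subset E$ be coherent sheaves. For $K\subset E$, put
\[
A=K/(K\cap E')\subset E/E',\qquad B=E'/(K\cap E').
\]
A locally closed subset $Y$ of a Quot scheme of $E$ is \emph{$E'$-saturated} if membership in $Y$ depends only on the subsheaves $K\cap E'\subset E'$ and $A\subset E/E'$.

\begin{lem}\label{lem:affine}
If $Y$ is $E'$-saturated and $\dim\Hom(A,B)>N$ at every point of $Y$, then $Y$ is $N$-negligible. The same holds for $\cO$-modules and subsets of $P_b(E)$.
\end{lem}

\begin{proof}
Stratify by the Hilbert polynomial of $E/(K+E')$. On each stratum these sheaves form a flat family, and hence so do the sheaves $B$. We obtain a morphism from the stratum to a product of Quot schemes of $E/E'$ and of $E'$.

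Let $\widetilde A\subset E$ be the preimage of $A$. The fiber of this morphism parametrizes the splittings of
\[
0\to B\to\widetilde A/(K\cap E')\to A\to0.
\]
So a non-empty fiber is an affine space under $\Hom(A,B)$, and (N1) and (N2) apply.
\end{proof}

\subsubsection{Two auxiliary spaces}
Let $W\neq0$ be a sheaf of finite length, and let $G\subsetneq E$ be coherent sheaves. Put
\begin{align*}
Y_b(G,W)&=\{(K,\varphi):\ K\in\Quot_b(G),\ \varphi\in\Hom(K,W)\},\\
Y'_b(G,E)&=\{\widetilde K\in\Quot_b(E):\ \widetilde K+G=E\}.
\end{align*}
By taking graphs, we identify the first space with the open subset of $\Quot_{b+\len W}(G\oplus W)$ where $\widetilde K\cap W=0$. Both spaces map to $\Quot_b(G)$, the second one by $K=\widetilde K\cap G$. We use the same notation for $\cO$-modules, with $P_b$ in place of $\Quot_b$.

\subsection{Tautological classes}\label{subsec:taut}
Let $\cK$ be a sheaf on $X\times S$, flat over a quasi-projective variety $S$, and let $p$, $q$ be the projections to $X$ and $S$. For $\alpha\in H^j(X,\Q)$ and $k\geq0$, let $\tau_k(\alpha)$ be the component of degree $j+2k$ of
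\[
-k!\,q_*\bigl(\ch(\cK)\cdot p^*(\alpha\cdot\td_X)\bigr).
\]
Sending $\alpha u^k$ to $\tau_k(\alpha)$ defines a ring homomorphism $\Lambda\to H^*(S,\Q)$. It commutes with pullback in $S$. It is unchanged when a sheaf pulled back from $X$ is added to $\cK$, since the generators of $\Lambda$ have positive degree.

\subsection{Boundedness}
Kernels, images and cokernels of maps between members of bounded families are bounded. So are their tensor products and their $\mathcal{H}om$ and $\mathcal{E}xt$ sheaves. The members of a bounded family become globally generated after one fixed twist. We also use the following results.
\begin{enumerate}[(B1)]
\item Reduced equidimensional subschemes of $X$ of bounded degree form a bounded family~\cite[\S2]{Gro}.
\item Consider pure $j$-dimensional quotients of the members of a bounded family of $j$-dimensional sheaves. If the coefficient of $t^{j-1}$ in their Hilbert polynomials is bounded above, then they form a bounded family~\cite[\S2]{Gro}, \cite[Lemma~1.7.9]{HL}.
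\item Consider $\mu$-semistable reflexive sheaves of fixed rank and degree. If the coefficient of $t^{d-2}$ in their Hilbert polynomials is bounded below, then they form a bounded family~\cite{Mar}, \cite[Theorem~4.4]{Lan}.
\end{enumerate}

\section{Quotients supported at one point}\label{sec:punctual}
Throughout this section, $G$ is a $g$-admissible $\cO$-module. It is essential for what follows that the bounds depend on nothing else about $G$.

\subsection{The statement}

\begin{thm}\label{thm:punctual}
Uniformly for $b\gg0$, the map $\kk[c_1,c_2,\dots]\to H^*(P_b(G),\kk)$ is an isomorphism in degrees $\leq N$.
\end{thm}

The proof is completed in \S\ref{subsec:punctual_end}. We first record some direct consequences of Lemma~\ref{lem:affine}.

\begin{lem}\label{lem:easy}
\leavevmode
\begin{enumerate}[\rm(i)]
\item $P_b(G)$ is non-empty and connected.
\item For $b\geq1$, the spaces $Y_b(G,W)$ and $Y'_b(G,E)$ are $0$-negligible.
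\item If $\dim G/\mm G\geq b+N+2$, then $\kk[c_1,\dots,c_b]\to H^*(P_b(G),\kk)$ is an isomorphism in degrees $\leq N$.
\end{enumerate}
\end{lem}

\begin{proof}
If $A\neq0$ is finitely generated and $B\neq0$ has finite length, then
\begin{equation}\label{eq:socle}
\Hom(A,B)\supset\Hom(A/\mm A,\soc B)\neq0.
\end{equation}

(i) Since $G$ has infinite length, it has a submodule $E'$ of colength $b$. For every other point of $P_b(G)$, both $A$ and $B$ are non-zero. Hence the complement of one point is $0$-negligible.

(ii) The non-empty fibers over $K\in P_b(G)$ are affine spaces under $\Hom(K,W)$ and $\Hom(E/G,G/K)$ respectively.

(iii) The submodules containing $\mm G$ form the Grassmannian of $b$-dimensional quotients of $G/\mm G$. Apply Lemma~\ref{lem:affine} to its complement, with $E'=\mm G$. There $B\neq0$, and $A$ is a vector space of dimension at least $N+2$. Now use (N4).
\end{proof}

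\subsection{Thin and thick submodules}

\begin{prop}\label{prop:local}
Uniformly for $b\gg0$, the spaces $Y_b(G,W)$ and $Y'_b(G,E)$ are $N$-negligible for all $W$ and $E$.
\end{prop}

\subsubsection{The order filtration}
Choose a non-zero homomorphism $\lambda:G\to\cO$. Let $e$ be the smallest $\mm$-adic order of an element of $\lambda(G)$, attained at $\lambda(w)$. Put $G_j=\lambda^{-1}(\mm^{j+e})$, so that $G_0=G$ and $\mm G_j\subset G_{j+1}$.

For $K\in P_b(G)$, let $a$ be the largest integer with $K\subset G_a$. It is at most $b$, because $\mm^bw\subset K$. We stratify our two spaces by $a$ and fix its value. Set
\[
h=N+1,\qquad c=h^2+1,\qquad s=2h^2+2.
\]
Call $K$ \emph{thick} if $\mm^{h^2}G_{a+c}\subset K$, and \emph{thin} otherwise. Thickness is a closed condition, so it is enough to treat the two loci separately.

\subsubsection{The thin locus}
We apply Lemma~\ref{lem:affine} with $E'=G_{a+c}\oplus W$ in the case of $Y_b$, and with $E'=G_{a+c}$ in the case of $Y'_b$.

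The thin locus is $E'$-saturated. Indeed, the image of $\widetilde K$ modulo $E'$ determines the value of $a$ and, for $Y'_b$, the condition $\widetilde K+G=E$. The intersection $\widetilde K\cap E'$ determines $K\cap G_{a+c}$ and, for $Y_b$, the condition $\widetilde K\cap W=0$.

In both cases, $A$ contains $K/(K\cap G_{a+c})$. Since $K\not\subset G_{a+1}$ and the order is additive on the regular ring $\cO$, we get $\ann A\subset\mm^c$. Moreover, $B$ surjects onto $G_{a+c}/(K\cap G_{a+c})$, so $\mm^{h^2}B\neq0$. By Lemma~\ref{lem:gruson}, $\dim\Hom(A,B)>h$. Hence the thin locus is $N$-negligible.

\subsubsection{The thick locus}
If $K$ is thick, then
\[
\mm^{a+s-1}G\subset K\subset G_a.
\]
In particular $b\leq g\,\ell(a+s-1)$. Thus $a>N\ell(s)$, uniformly for $b\gg0$. Note also that $\dim\mm^j/\mm^{j+1}\geq j+1$, because $d\geq2$.

The module $K/\mm^sK$ surjects onto the image of $K$ in $G/G_{a+s}$. This image contains that of $\mm^{a+s-1}w$, which has dimension at least $a$. Therefore
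\[
\dim K/\mm K\geq a/\ell(s)>N.
\]
The submodule $(\mm^{a-1}w+K)/K$ of $G/K$ is killed by $\mm^s$. It has length at least $a$, as we see by mapping it to $G/G_a$. Applying the same count of generators to its Matlis dual gives
\[
\dim\soc(G/K)\geq a/\ell(s)>N.
\]
By~\eqref{eq:socle}, both $\Hom(K,W)$ and $\Hom(E/G,G/K)$ have dimension greater than $N$. So the fibers of our two spaces over a thick $K$ are $N$-negligible. This proves Proposition~\ref{prop:local}. \qed

\subsection{Adding free summands}\label{subsec:punctual_end}

\begin{lem}\label{lem:add}
Uniformly for $b\gg0$, and for all $s$, the closed embedding
\[
P_b(G)\hookrightarrow P_b(G\oplus\cO^s),\qquad K\mapsto K\oplus\cO^s,
\]
has $N$-negligible complement.
\end{lem}

\begin{proof}
For $\widetilde K$ in the complement, $W=\cO^s/(\widetilde K\cap\cO^s)$ has length $e\geq1$. Stratify by $e$, and map each stratum to $P_e(\cO^s)$. The fiber over $W$ is $Y_{b-e}(G,W)$.

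By Corollary~\ref{cor:gruson}, there is an $e_0=e_0(d,N)$ such that $\dim\Hom(K,W)>N$ for all $K\in P_{b-e}(G)$ when $e>e_0$. In that case the fiber is $N$-negligible by (N2). When $e\leq e_0$, the integer $b-e$ is large and Proposition~\ref{prop:local} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:punctual}]
The embedding of Lemma~\ref{lem:add} is compatible with the tautological bundles. Take $s\geq b+N+2$ and $b\geq N$, and combine (N4) with Lemma~\ref{lem:easy}(iii).
\end{proof}

\section{Connectivity of the bar construction and quotients of finite length}\label{sec:points}
From now on, $G$ is a $g$-admissible sheaf on $X$. We globalize the results of \S\ref{sec:punctual}, passing first to intervals, then to open subsets, and finally to $X$. We assume $N\geq1$.

\subsection{Intervals}
Fix $b\geq1$ and a field $\kk$. In this subsection and the next, negligibility refers to $\kk$; the bounds will not depend on it. Put $\cH_n=\bigoplus_iR^i\pi_{n*}\kk$.

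An \emph{adapted interval} is a locally closed subset $I\subset X$, homeomorphic to $(0,1)$ or $[0,1)$, with the following property: for all $n\leq b$, the restriction of $\cH_n$ to the diagonal $X\subset\Sym^nX$ is constant along $(0,1)$.

\begin{lem}\label{lem:interval}
If $I$ is adapted, then $\Quot_b(G)_I$ is $0$-negligible. Uniformly for $b\gg0$, it is $N$-negligible.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:easy}(i), this space is proper with connected non-empty fibers over $\Sym^bI$. It is therefore connected and non-compact, which gives the first claim.

\emph{Step 1: the bar construction.} The space $\Sym^bI$ is a union of open faces of a simplex. Its $k$-dimensional faces are indexed by the decompositions $b=b_0+b_1+\dots+b_k$. Here $b_0\geq0$ is the multiplicity at the endpoint $0$, and $b_1,\dots,b_k\geq1$ are the multiplicities at successive interior points.

Fix an interior point $x$. Let $\sA_n=H_*(P_n(G_x),\kk)$, and let $\sM_n$ be the corresponding group at the endpoint. If $I$ is open, put instead $\sM_0=\kk$ and $\sM_n=0$ for $n>0$. We call $n$ the \emph{weight}. By \S\ref{sss:fact}, $\cH_b$ is constant on each face, with fiber dual to $\sM_{b_0}\otimes\sA_{b_1}\otimes\dots\otimes\sA_{b_k}$.

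Consider the generization maps that split one point into two. Their duals are maps
\[
\sA_i\otimes\sA_j\to\sA_{i+j},\qquad \sM_i\otimes\sA_j\to\sM_{i+j}\qquad(i+j\leq b).
\]
By factorization, every generization map between adjacent faces is obtained by tensoring one of these with identities. Since generization is transitive, $\sA$ is an associative algebra and $\sM$ is a right $\sA$-module. Here and below, we ignore all weights greater than $b$; this is harmless, as no operation lowers the weight.

The cellular complex computing $H^*_c(\Sym^bI,\cH_b)$ is now dual to the weight $b$ part of the bar complex $\sM\otimes\sA_{>0}^{\otimes\bullet}$. Hence
\begin{equation}\label{eq:bar}
H^k_c(\Sym^bI,R^i\pi_{b*}\kk)^\vee\simeq\Tor_k^{\sA}(\sM,\kk)_{\text{weight }b,\ \text{degree }i}.
\end{equation}

\emph{Step 2: the estimate.} We only need $i\leq N$, so we divide $\sA$ and $\sM$ by their parts of degree greater than $N$. Let $\sigma\in\sA_1$ be the class of a point.

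The dual of right multiplication by $\sigma$ is a ring homomorphism $H^*(P_{n+1})\to H^*(P_n)$. It sends $c_j$ to $c_j$, because these classes are defined on all of $\Quot_{n+1}(G)$ and the tautological bundle is additive under factorization. By Theorem~\ref{thm:punctual}, there is an $L=L(d,g,N)\geq1$ such that right multiplication by $\sigma$ is bijective on $\sA_n$ and on $\sM_n$ for $L\leq n<b$.

Let $\sC=(\sA\xrightarrow{\cdot\sigma}\sA)$, placed in homological degrees $1$ and $0$, with the source shifted by one in weight. This is a complex of free left modules. The homology of both $\sC$ and $\sM\otimes_{\sA}\sC$ lies in weights $\leq L$. The kernel $\sC_+$ of the augmentation $\sC\to\kk$ has homology in homological degrees $0,1$ and in weights $1,\dots,L$. These homology modules are therefore filtered by copies of $\kk$ of weight at most $L$.

Let $t_k$ be the largest weight of $\Tor_k^{\sA}(\sM,\kk)$, with $t_k=-\infty$ if this group vanishes. The exact sequence
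\[
H_k(\sM\otimes_{\sA}\sC)\to\Tor_k^{\sA}(\sM,\kk)\to H_{k-1}(\sM\otimes^{\mathbb L}_{\sA}\sC_+)
\]
gives $t_k\leq\max(L,\,t_{k-1}+L,\,t_{k-2}+L)$. By induction, $t_k\leq(k+1)L$.

Thus, for $b>(N+1)L$, the groups~\eqref{eq:bar} vanish whenever $i,k\leq N$. The Leray spectral sequence of $\pi_b$ finishes the proof.
\end{proof}

\subsection{Open subsets}

\begin{prop}\label{prop:open}
Uniformly for $b\gg0$, the space $\Quot_b(G)_{X\setminus Z}$ is $N$-negligible for every non-empty Zariski closed subset $Z\subset X$.
\end{prop}

\begin{proof}
Choose a triangulation of $X$ in which $Z$ is a subcomplex, and such that the sheaves $\cH_n|_X$, $n\leq b$, are constant on open simplices. Choose a spanning tree of the $1$-skeleton, rooted at a vertex of $Z$. Attach to each vertex outside $Z$ the open edge leading from it toward the root.

This partitions $X\setminus Z$ into half-open edges, the remaining open edges, and open simplices of dimension at least $2$. List the half-open edges first, by increasing distance from the root, and then the other pieces by increasing dimension. Every initial union of pieces is closed in $X\setminus Z$. By \S\ref{sss:fact} and (N1), it suffices to treat the products
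\begin{equation}\label{eq:product}
\prod_\Sigma\Quot_{b_\Sigma}(G)_\Sigma,\qquad\sum_\Sigma b_\Sigma=b,
\end{equation}
where $\Sigma$ runs over the pieces.

Let $L$ be the bound of Lemma~\ref{lem:interval}. We claim that a factor with $b_\Sigma\geq1$ is $0$-negligible, and that it is $N$-negligible if $b_\Sigma>NL$. For edges, this is the lemma. Otherwise, write $\Sigma\simeq\mathbb R^k\times(0,1)$ and project to $\Sym^{b_\Sigma}\mathbb R^k$. Each fiber is a product of spaces $\Quot_n(G)_I$, with $I$ adapted and $n\geq1$. If $b_\Sigma>NL$, then either some $n$ exceeds $L$ or there are more than $N$ factors. The claim follows from (N2) and (N3).

The same pigeonhole argument shows that~\eqref{eq:product} is $N$-negligible for $b>N^2L$. This bound does not involve the triangulation.
\end{proof}

\begin{cor}\label{cor:global}
Uniformly for $b\gg0$, the spaces $Y_b(G,W)$ and $Y'_b(G,E)$ are $N$-negligible for all sheaves $W$ and $E$.
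\end{cor}

\begin{proof}
Let $Z$ be the support of $W$, respectively of $E/G$. Stratify by the length $a$ of the quotient outside $Z$. Each stratum is the product of $\Quot_a(G)_{X\setminus Z}$ with the part of $Y_{b-a}$ or $Y'_{b-a}$ lying over $\Sym^{b-a}Z$.

If $a$ is large, the first factor is $N$-negligible by Proposition~\ref{prop:open}. Otherwise $b-a$ is large. The fibers of the second factor over $\Sym^{b-a}Z$ are products of the local spaces of \S\ref{sec:punctual}. A cycle of large degree either has more than $N$ points or has a point of large multiplicity. We conclude by Lemma~\ref{lem:easy}(ii), Proposition~\ref{prop:local} and (N3).
\end{proof}

\subsection{The tautological classes}

\begin{prop}\label{prop:points}
Uniformly for $b\gg0$, the map $\Lambda\to H^*(\Quot_b(G),\Q)$ is an isomorphism in degrees $\leq N$.
\end{prop}

\begin{proof}
The proof of Lemma~\ref{lem:add} applies on $X$, with Corollary~\ref{cor:global} in place of Proposition~\ref{prop:local}. So once $b$ is large, we may replace $G$ by $G^+=G\oplus\cO_X^s$ for any $s$. We take $s=b(M+1)$ with $M\geq N+3$, and we assume $b\geq N$.

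A point of $X\times\PP^M$ gives a quotient of $\cO_X^{M+1}$ of length one. Taking direct sums defines
\[
\iota:S=(X\times\PP^M)^b\to\Quot_b(G^+).
\]
The map $\rho=\pi_b\circ\iota$ is invariant under the symmetric group $\mathfrak S_b$. Pullback followed by averaging gives a morphism
\[
R\pi_{b*}\Q\to(R\rho_*\Q)^{\mathfrak S_b}.
\]

We compute it on the stalks at $\sum b_xx$, in degrees $\leq N+1$. By Lemma~\ref{lem:easy}(iii), the source is $\bigotimes_x\Q[c_1,\dots,c_{b_x}]$. The target is the ring of invariants of $\prod_x\mathfrak S_{b_x}$ in $\Q[u_1,\dots,u_b]$, where the $u_i$ are the hyperplane classes. Chern classes go to elementary symmetric functions, so the map is an isomorphism in these degrees. Consequently,
\[
H^*(\Quot_b(G^+),\Q)\simeq H^*(S,\Q)^{\mathfrak S_b}
\]
in degrees $\leq N$. In these degrees, the right hand side is $(V^{\otimes b})^{\mathfrak S_b}$ with $V=H^*(X,\Q)[u]$.

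By Grothendieck--Riemann--Roch, $\iota^*\tau_k(\alpha)$ is the power sum $\sum_i(\alpha u^k)_i$. A product of $n\leq b$ power sums of elements $f_1,\dots,f_n\in V^{>0}$ is a non-zero multiple of the symmetrization of $f_1\otimes\dots\otimes f_n\otimes1\otimes\dots\otimes1$, plus terms with fewer factors of positive degree. So the power sums freely generate the invariants in degrees $\leq b$.
\end{proof}

\section{Quotients supported on curves}\label{sec:curves}
We come to the fibers of $\varpi_m$. In this section, \emph{pure} means pure of dimension one, with the zero sheaf allowed.

\subsection{The statement}
Consider a bounded family of pairs $G'\subset G$, where $G$ has positive rank and $G/G'$ is pure. Let $\gamma$ be the cycle of $G/G'$, and put $n'=\chi(G/G')$. Fix $g$ and $\delta\geq1$ such that $G'$ is $g$-admissible and $\deg\gamma\leq\delta$ throughout the family.

\begin{thm}\label{thm:curves}
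If $n-n'$ exceeds a bound depending only on the family and on $N$, then the closed subset
\[
\Quot_{n-n'}(G')\subset Q_n(G,\gamma)
\]
has $N$-negligible complement.
\end{thm}

The proof is given in \S\ref{subsec:curves_end}, after two estimates.

\subsection{Estimates for one-dimensional sheaves}

\begin{lem}\label{lem:tor}
Let $T$ be pure of degree $\leq\delta$. For every $x\in X$, the spaces $\Tor_1(T,\C_x)$ and $\Ext^1(T,\C_x)$ have dimension at most $d\delta$.
\end{lem}

\begin{proof}
The two spaces are dual. Let $z_1$ be a local equation of a general hyperplane through $x$, and extend it to a regular system of parameters $z_1,\dots,z_d$. Then $z_1$ is injective on $T_x$, and $\len(T_x/z_1T_x)\leq\delta$. Hence $\Tor_1(T,\C_x)$ is the first Koszul homology of $z_2,\dots,z_d$ on a module of length at most $\delta$.
\end{proof}

\begin{lem}\label{lem:hom}
There is a constant $\kappa$, depending only on the family, with the following property. If $A\subset G/G'$ is non-zero and $B$ is a pure quotient of $G'$ with the same cycle as $A$, then
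\[
\dim\Hom(A,B)\geq\frac{\chi(B)-\chi(A)}{2\delta}-\kappa.
\]
\end{lem}

\begin{proof}
Recall that $T\mapsto T^D=\mathcal{E}xt^{d-1}(T,\omega_X)$ is a contravariant involution on pure sheaves~\cite[\S1.1]{HL}. It preserves cycles, changes the sign of $\chi$, and takes injections to maps that are surjective at the generic points of the support.

By (B1), we can choose $\rho\geq0$ such that, throughout the family and for all integral curves $C$ of degree $\leq\delta$,
\begin{itemize}
\item the sheaves $G'(\rho)$, $(G/G')^D(\rho)$ and $I_C(\rho)$ are globally generated, and
\item $\cO_C^D$ embeds in $\cO_C(\rho)$.
\end{itemize}

We make an observation. Suppose that $T$ is pure of degree $\leq\delta$, and that a section $f$ of $T(-t)$ is non-zero at the generic point of $C$. Then
\begin{equation}\label{eq:embed}
\cO_C(t-\delta\rho)\hookrightarrow T.
\end{equation}
Indeed, if the support of $f$ has another component $C'$, multiply $f$ by a section of $I_{C'}(\rho)$ that does not vanish on $C$. If the support is $C$ but $I_Cf\neq0$, multiply $f$ by a section of $I_C(\rho)$ that does not kill it. Each step lowers the degree of the subsheaf generated by $f$, and keeps $f$ non-zero along $C$. After fewer than $\delta$ steps, the annihilator of $f$ is $I_C$. Multiplying by a power of a general linear form gives~\eqref{eq:embed}.

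We may assume that $\chi(B)>\chi(A)$. Let $t\geq0$ be the largest integer with $2\delta t<\chi(B)-\chi(A)$. One of $B(-t)$ and $A^D(-t)$ has positive Euler characteristic, and hence a non-zero section. By purity, this section is non-zero at the generic point of some component $C$ of the common support. By the choice of $\rho$, both $B(\rho)$ and $A^D(\rho)$ also have sections that are non-zero there. So~\eqref{eq:embed} gives
\[
\cO_C(t_1-\delta\rho)\hookrightarrow B,\qquad\cO_C(t_2-\delta\rho)\hookrightarrow A^D,\qquad t_1+t_2=t-\rho.
\]

Dualizing the second embedding gives a non-zero map $A\to\cO_C(\delta\rho+\rho-t_2)$. Composition then embeds $H^0(\cO_C(t-2\delta\rho-2\rho))$ in $\Hom(A,B)$. Since $h^0(\cO_C(k))\geq k+1$, the lemma follows.
\end{proof}

\subsection{Concluding the proof of Theorem~\ref{thm:curves}}\label{subsec:curves_end}

\subsubsection{The strata}
Let $K\in Q_n(G,\gamma)$ with $K\not\subset G'$, and put
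\[
A=K/(K\cap G'),\qquad B=G'/(K\cap G').
\]
Then $A$ is a non-zero subsheaf of $G/G'$, so it is pure. The sheaf $G/(K+G')$ is the cokernel of both $A\hookrightarrow G/G'$ and $B\hookrightarrow G/K$. Hence $A$ and $B$ have the same cycle, and $\chi(B)-\chi(A)=n-n'$.

Let $B_0\subset B$ be the largest subsheaf of finite length, let $b$ be its length, and put $B_1=B/B_0$. First stratify by the Hilbert polynomial of $G/(K+G')$, so that $B$ varies in a flat family. For $t$ large we have $b=h^0(B(-t))$ on the whole stratum. So $b$ is semicontinuous, and we stratify further by $b$. On the resulting strata, the spaces $H^0(B(-t))$ form a vector bundle and generate $B_0(-t)$. Hence $B_1$ also varies in a flat family.

Let $L$ be the bound of Corollary~\ref{cor:global} for $(g+d\delta)$-admissible sheaves. We distinguish two kinds of strata.

\subsubsection{The strata with $b\leq L$}
These are $G'$-saturated. We have an exact sequence
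\[
\Hom(A,B)\to\Hom(A,B_1)\to\Ext^1(A,B_0).
\]
By Lemmas~\ref{lem:tor} and~\ref{lem:hom},
\[
\dim\Hom(A,B)\geq\frac{n-n'-L}{2\delta}-\kappa-Ld\delta.
\]
This exceeds $N$ when $n-n'$ is large, and Lemma~\ref{lem:affine} applies.

\subsubsection{The strata with $b>L$}
Let $G''$ be the kernel of $G'\to B_1$, and put $E=K+G''$. Then
\[
E\cap G'=G'',\qquad E/G''=A\neq0,\qquad E/K=B_0.
\]
The Hilbert polynomial of $G/E$ is constant, so $K\mapsto E$ is a morphism from the stratum to a Quot scheme of $G$.

Its fiber over $E$ is $Y'_b(G'',E)$. One inclusion is clear. For the other, let $K\subset E$ have colength $b$ and satisfy $K+G''=E$. Then $K$ has image $A$ in $G/G'$, and $K\cap G'$ has colength $b$ in $G''$. As $G'/G''$ is pure, $K$ lies in the same stratum and maps to $E$.

By Lemma~\ref{lem:tor} applied to $B_1$, the sheaf $G''$ is $(g+d\delta)$-admissible. So the fiber is $N$-negligible by Corollary~\ref{cor:global}, even though the sheaves $G''$ need not be bounded as $n$ varies. This proves Theorem~\ref{thm:curves}. \qed

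\subsection{Two consequences}
In both statements, $n-n'$ is large in terms of the family and $N$.

\begin{cor}\label{cor:fiber}
The map $\Lambda\to H^*(Q_n(G,\gamma),\Q)$ is an isomorphism in degrees $\leq N$.
\end{cor}

\begin{proof}
Combine Theorem~\ref{thm:curves}, (N4) and Proposition~\ref{prop:points}.
\end{proof}

\begin{cor}\label{cor:cones}
For $x\in X$, the total spaces of the linear spaces over $Q_n(G,\gamma)$ with fibers $\Hom(K,\C_x)$ and $\Hom(\C_x,G/K)$ are $N$-negligible.
\end{cor}

\begin{proof}
They are the complements of the closed embeddings
\begin{align*}
Q_n(G,\gamma)&\hookrightarrow Q_n(G\oplus\C_x,\gamma),& K&\mapsto K\oplus\C_x,\\
Q_{n-1}(G,\gamma)&\hookrightarrow Q_n(G\oplus\C_x,\gamma),& K&\mapsto K\oplus0,
\end{align*}
with $n$ shifted by one in the first case. By (N4), it suffices to show that both embeddings induce isomorphisms on cohomology in degrees $\leq N$.

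Apply Theorem~\ref{thm:curves} to $G'\subset G$ and to $G'\oplus\C_x\subset G\oplus\C_x$. This reduces us to the same embeddings for the pair $(G',0)$ in place of $(G,\gamma)$. With $b=n-n'$, their complements are $Y_{b-1}(G',\C_x)$ and $Y'_b(G',G'\oplus\C_x)$. Now use Corollary~\ref{cor:global}.
\end{proof}

\section{From the fibers to the moduli spaces}\label{sec:global}
We return to the setting of \S\ref{sss:spaces}. After showing that $\cB$ is bounded and that $\varpi_m$ is proper, we prove Theorems~\ref{thm:main} and~\ref{thm:integral}.

\subsection{Boundedness of the base}

\begin{lem}\label{lem:bounded}
As $(G,\gamma)$ runs through $\cB$, the sheaves $G$ and the degrees of the cycles $\gamma$ are bounded. Moreover, one can choose subsheaves $G'\subset G$, with $G/G'$ pure of cycle $\gamma$, so that the pairs $G'\subset G$ form a bounded family.
\end{lem}

\begin{proof}
The Hilbert polynomial of $K$ is fixed up to its constant term. The sheaves $F$ are bounded: this is trivial in case (Q), and it follows from (B3) in case (M), since $d\geq3$.

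Let $G_j\subset F$ be the largest subsheaf containing $K$ with $\dim G_j/K\leq j$. Thus $G_d=F$ and $G_1=G$. Suppose that $j\geq2$ and that the sheaves $G_j$ are bounded. Then the non-constant coefficients of the Hilbert polynomial of $G_j/K$ are bounded.

The sheaf $G_j/G_{j-1}$ is zero or pure of dimension $j$. It has the same multiplicity as $G_j/K$, say at most $e$, and its coefficient of $t^{j-1}$ is at most that of $G_j/K$. If $Z$ is its reduced support, then it is a quotient of $G_j/I_Z^eG_j$. By (B1) and (B2), these sheaves are bounded, and hence so are the $G_{j-1}$. By descending induction, the sheaves $G$ are bounded. So is the linear coefficient $\deg\gamma$ of the Hilbert polynomial of $G/K$.

For an integral curve $C$ of bounded degree, the sheaves $\mathcal{H}om(G,\cO_C)$ are non-zero and bounded. Thus there is a non-zero map $G\to\cO_C(\rho)$ with $\rho$ fixed. Its image is pure with cycle $C$, and its kernel is bounded and has positive rank. Repeating this for the components of $\gamma$, counted with multiplicity, produces $G'$.
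\end{proof}

\subsubsection{The fibers}\label{sss:fibers}
Put $n=\chi(G)-\chi(K)$, where $\chi(K)$ is determined by $v$ and $m$. The natural map $Q_n(G,\gamma)\to\cM_m$ is a homeomorphism onto $\varpi_m^{-1}(G,\gamma)$.

This is clear in case (Q). In case (M), a subsheaf in $Q_n(G,\gamma)$ agrees with $G$ in codimension one, so it is stable with double dual $G^{\vee\vee}$. An isomorphism between two such subsheaves extends to an automorphism of $G^{\vee\vee}$, which is a scalar. So the map is injective, and its source is compact.

By Lemma~\ref{lem:bounded}, the integer $n-n'=\chi(G')-\chi(K)$ differs from $m$ by a bounded amount. Hence $\varpi_m$ is surjective for $m\gg0$, and the results of \S\ref{sec:curves} apply to all its fibers at once.

\subsection{The topology of the base}

\begin{lem}\label{lem:proper}
For any $m$ and $m'$, the set
\[
\cR=\{(K,K')\in\cM_m\times\cM_{m'}:\ \varpi_m(K)=\varpi_{m'}(K')\}
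\]
is Zariski closed, and it is proper over each factor.
\end{lem}

\begin{proof}
By Noetherian induction, each moduli space is covered by finitely many varieties over which $K$, $G$ and $G/K$ vary in flat families. Hence $\cR$ is constructible, and we may test the assertions on curves, allowing finite base change.

Let $S$ be a smooth curve with a point $0$, and put $S^\circ=S\setminus\{0\}$. Let $\cK$ be a family in $\cM_m$ over $S$. Let $\cK'^{\circ}$ be a family in $\cM_{m'}$ over $S^\circ$ that has, fiber by fiber, the same image in $\cB$. Since $\cM_{m'}$ is separated, it suffices to extend $\cK'^{\circ}$ to a family $\cK'$ with $(K_0,K'_0)\in\cR$. We may shrink $S$ around $0$.

In case (Q), take the flat limit inside $F$. In case (M), identify the double duals over $S^\circ$, and regard both families as subsheaves of the sheaf of rational sections of $\cK$. Let $\cK'$ consist of the rational sections that lie in $\cK'^{\circ}$ over $S^\circ$, and in $\cK$ at the generic point of $X\times\{0\}$. By~\cite[Proposition~6]{Lgt}, this is the unique coherent extension that is flat, has torsion-free special fiber, and has the prescribed stalk at that generic point. In particular, the same recipe applied to $\cK|_{S^\circ}$ returns $\cK$.

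Put $\cJ=\cK\cap\cK'$. In both cases, the construction shows that a local parameter at $0$ acts injectively on $\cK/\cJ$ and on $\cK'/\cJ$. After shrinking $S$, these sheaves are therefore flat. Their general fibers have dimension $\leq1$ and equal cycles, so by \S\ref{sss:cycles} the same holds at $0$.

Thus $K_0$ and $K'_0$ contain a common subsheaf $J_0$, with quotients of dimension $\leq1$ having the same cycle. It follows that $K'_0$ is stable in case (M), and that $(K_0,K'_0)\in\cR$ in both cases.
\end{proof}

\subsubsection{}\label{sss:topology}
Suppose that $\varpi_m$ is surjective, and give $\cB$ the quotient topology. By Lemma~\ref{lem:proper} with $m'=m$, we are dividing a locally compact Hausdorff space by a proper equivalence relation. Hence $\cB$ is locally compact Hausdorff and $\varpi_m$ is proper~\cite[I, \S10]{Bou}.

If $\varpi_{m'}$ is also surjective, then $\cR\to\cB$ is a proper surjection for both quotient topologies. So the two topologies agree. This proves the first assertion of Theorem~\ref{thm:main}.

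\subsection{Rational cohomology}

\subsubsection{Normalization}\label{sss:normalize}
In case (Q), the map $\Lambda\to H^*(\cM_m,\Q)$ is defined by the universal subsheaf. In case (M), a universal sheaf $\cK$ exists only on the moduli stack, and we use the usual normalization. Fix $x\in X$. Scalars act trivially on the perfect complex
\[
\cK^{\otimes^{\mathbb L}r}\otimes q^*\det(\cK|^{\mathbb L}_{x})^{-1},
\]
so it descends to $X\times\cM_m$. In \S\ref{subsec:taut}, we replace $\ch(\cK)$ by the $r$-th root of its Chern character that has constant term $r$.

On a fiber $Q_n(G,\gamma)$, we may compute this class with the universal subsheaf of $G$. The universal quotient is supported in relative codimension at least two, so it has trivial determinant~\cite{KnM}. Hence our classes restrict to the tautological classes of $Q_n(G,\gamma)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The tautological classes of degree $\leq N+1$ define a morphism of complexes of sheaves on $\cB$,
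\[
\bigoplus_{i\leq N+1}\Lambda^i\otimes\Q_{\cB}[-i]\to R\varpi_{m*}\Q.
\]
By proper base change, \S\ref{sss:fibers} and Corollary~\ref{cor:fiber}, it is an isomorphism on stalk cohomology in degrees $\leq N+1$ once $m$ is large. Its cone therefore lies in degrees $\geq N+1$. Taking cohomology on $\cB$ gives the theorem.
\end{proof}

\subsection{Integral cohomology}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
Under our hypotheses, each $\cM_m$ is projective and has a universal family~\cite[\S4.6]{HL}. Fix $x\in X$ and $N>i$.

Let $V\to\cM_m$ be the linear space with fibers $\Hom(K,\C_x)$. Let $V'\to\cM_{m+1}$ be the linear space with fibers $\Hom(\C_x,F/K')$ in case (Q), and $\Ext^1(\C_x,K')$ in case (M). In both cases, the latter equals $\Hom(\C_x,G/K')$; in case (M) we use that $\Ext^1(\C_x,G)=\Hom(\C_x,F/G)=0$. The projectivizations of $V$ and $V'$ are both identified with the Hecke correspondence
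\[
\cN=\{K'\subset K:\ K\in\cM_m,\ K/K'\simeq\C_x\}.
\]

We claim that $V$ and $V'$ are $N$-negligible for $m\gg0$. Their fibers over $\cB$ are the spaces of Corollary~\ref{cor:cones}, twisted in case (M) by a line bundle. The twist does not matter. Indeed, the twisted and untwisted spaces are the bases of two principal $\C^\times$-bundles with the same total space, and passing to such a bundle raises the lowest degree of $H^*_c$ by exactly one. The claim now follows from (N2).

Embed $V$ in a Hermitian vector bundle, and let $S\subset V$ be the set of unit vectors. Since $V$ is $N$-negligible, $H^j(\cM_m,\Z)\to H^j(S,\Z)$ is an isomorphism for $j<N$. The projection $S\to\cM_m$ factors through the circle bundle $S\to\cN$. So the Gysin sequence of the latter splits, and
\[
H^i(\cN,\Z)\simeq H^{i-2}(\cN,\Z)\oplus H^i(\cM_m,\Z).
\]
Using $V'$, we get the same formula with $\cM_{m+1}$ in place of $\cM_m$. The theorem follows by cancellation for finitely generated abelian groups.
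\end{proof}

\section{Applications}

\subsection{Hilbert and Quot schemes of curves}

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
We are in case (Q), and $G=F$ for every $K$. By the construction at the end of the proof of Lemma~\ref{lem:bounded}, every effective cycle of class $\beta$ occurs. So $\cB\to\Chow_\beta(X)$ is a continuous bijection of compact Hausdorff spaces, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsubsection{Connectedness}
In degree zero, the corollary says that for $n\gg0$, the connected components of $\Quot(F,\beta,n)$ correspond to those of $\Chow_\beta(X)$.

Ramkumar~\cite{Ram} asks when a Quot scheme of a vector bundle on projective space is connected, and gives a disconnected example on $\PP^2$ with Hilbert polynomial $t+1$. Chow varieties of projective space are connected. Hence, for every bundle on $\PP^d$ and every $e\geq0$, the Quot scheme with Hilbert polynomial $et+n$ is connected for $n\gg0$.

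\subsubsection{Odd cohomology}
Chen and Hu~\cite{CH} show that the Chow variety of curves of degree $e\geq13$ in $\PP^3$ has $b_{8e-37}\geq2$. By Corollary~\ref{cor:curves}, the same inequality holds for $\Hilb^{et+n}(\PP^3)$ when $n\gg0$.

\subsection{An example in rank two}
Consider stable sheaves on $\PP^3$ with $r=2$, $c_1=-1$ and $c_2=1$, whose moduli spaces are studied in~\cite{ABJR}. A stable reflexive sheaf with $r=2$ and $c_1=-1$ has $c_2\geq1$. Those with $c_2=1$ have $c_3=1$ and are parametrized by $\PP^3$~\cite{Har}. Thus $\gamma=0$ throughout, and $\cB\simeq\PP^3$ by \S\ref{sss:topology}. As $c_3\to-\infty$ through odd values, the Poincar\'e polynomials of these moduli spaces converge coefficientwise to
\[
\frac{1+t^2+t^4+t^6}{(1-t^2)^2(1-t^4)^3\prod_{k\geq3}(1-t^{2k})^4}=1+3t^2+9t^4+23t^6+\cdots.
\]

\appendix
\section{Homomorphisms out of an almost faithful module}\label{app}

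\subsection{The estimate}
This appendix contains the piece of commutative algebra used in \S\ref{sec:punctual} and \S\ref{sec:points}.

\begin{lem}\label{lem:gruson}
Let $h\geq1$. Let $A$ be a finitely generated $\cO$-module with $\ann A\subset\mm^{h^2+1}$, and let $B$ be an $\cO$-module of finite length. If $\dim\Hom(A,B)\leq h$, then
\[
\mm^{h^2}B=0\qquad\text{and}\qquad\len B\leq h\,\ell(h^2).
\]
\end{lem}

\begin{proof}
We may assume that $B\neq0$. Let $D$ be its Matlis dual. By~\eqref{eq:socle}, both $A$ and $D$ are generated by $h$ elements. The module $A\otimes D$ is dual to $\Hom(A,B)$, so it is killed by $\mm^h$.

Choose a presentation of $A$ with $h$ generators, writing the relations as columns. Let $\Phi_i$ be the ideal of minors of size $h-i$, so that
\[
\Phi_0\subset\Phi_1\subset\dots\subset\Phi_h=\cO,\qquad\Phi_0\subset\ann A.
\]
For $i\geq1$, choose $h-i$ columns and $h-i+1$ rows. Adjoining a variable column and taking the determinant gives a linear map $\cO^h\to\Phi_i$. It sends relations into $\Phi_{i-1}$, so it induces a map $A\to\Phi_i/\Phi_{i-1}$. The images of all these maps generate $\Phi_i/\Phi_{i-1}$.

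Hence $\Phi_iD/\Phi_{i-1}D$ is a quotient of a sum of copies of $A\otimes D$, and it is killed by $\mm^h$. Therefore
\[
\mm^{h^2}D\subset\Phi_0D\subset\mm^{h^2+1}D.
\]
By Nakayama's lemma, $\mm^{h^2}D=0$. Both assertions follow.
\end{proof}

\begin{cor}\label{cor:gruson}
Let $A$ be a coherent sheaf on $X$, or a finitely generated $\cO$-module, of positive rank. If $B$ has finite length greater than $h^2\ell(h^2)$, then $\dim\Hom(A,B)>h$.
\end{cor}

\begin{proof}
Suppose that $\dim\Hom(A,B)\leq h$. By~\eqref{eq:socle}, $B$ is supported at no more than $h$ points. The stalks of $A$ are faithful, so by Lemma~\ref{lem:gruson} the length of $B$ at each point is at most $h\,\ell(h^2)$.
\end{proof}

\end{document}
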